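\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Net}{\mathrm{Net}}
\newcommand{\LU}{\mathrm{LU}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Sharpness of the percolation phase transition for the stationary distributions of the voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
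In dimension $d\ge3$, the extremal stationary distributions of the voter model on $\Z^d$ form a family $\{\mu_\alpha:\alpha\in[0,1]\}$ indexed by the density of opinion~1. The sites holding this opinion define a percolation model with non-summable correlations and a critical density $\alpha_c$. We prove that the phase transition is sharp, for every $d\ge3$ and every range of interaction, including the nearest-neighbour case. For all $\alpha<\alpha_c$, connection probabilities decay stretched exponentially. For all $\alpha>\alpha_c$, local uniqueness holds up to a stretched exponential error, so the infinite cluster is unique and finite clusters have stretched exponential tails. The main new tool is a differential inequality for a voter model with noise in its distant past. It compares $\mu_\alpha$ with finite-range measures, and gives a sprinkled decorrelation inequality that requires neither a large range nor fast stirring.
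\end{abstract}
{\small
\textbf{\textit{Keywords:}} Voter model $\cdot$ Dependent percolation $\cdot$ Sharp phase transition $\cdot$ Local uniqueness $\cdot$ Coalescing random walks

\textbf{\textit{Mathematics Subject Classification:}} 60K35 $\cdot$ 82C22 $\cdot$ 82B43
}

\section{Introduction}
The \emph{voter model}, due to Clifford and Sudbury~\cite{CS73} and Holley and Liggett~\cite{HL75}, is one of the basic interacting particle systems. Fix a dimension $d\ge3$ and an integer \emph{range} $\mathsf R\ge1$. Each site of $\Z^d$ holds an opinion, 0 or 1. At rate 1 it replaces this opinion by that of another site, chosen uniformly within $\ell^1$-distance $\mathsf R$. The nearest-neighbour model is the case $\mathsf R=1$.

The extremal stationary measures form a family $\{\mu_\alpha:\alpha\in[0,1]\}$, where $\alpha$ is the density of 1's; see~\cite{Lig85}. They are translation invariant, ergodic and stochastically increasing in $\alpha$. Their correlations decay like $|x-y|^{2-d}$, and they neither dominate nor are dominated by a non-degenerate product measure~\cite{ST19,RV17b}.

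Call a site \emph{open} if it holds opinion 1, and let
\[
\alpha_c:=\sup\{\alpha\in[0,1]:\mu_\alpha(\text{there is an infinite open cluster})=0\},
\]
where clusters are taken in the nearest-neighbour lattice. The study of this percolation model goes back to~\cite{LS86,BLM87}. R\'ath and Valesin~\cite{RV17a} proved that $0<\alpha_c<1$ if $d\ge5$ or $\mathsf R$ is large. In~\cite{RV17b} they proved that $\alpha_c$ converges to the Bernoulli threshold as $\mathsf R\to\infty$. Astoquillca, Severo, Szab\'o and Valesin~\cite{ASSV24} obtained the same limit when fast stirring is added to the nearest-neighbour dynamics.

These results are perturbative. For a given model, they leave an interval of densities around $\alpha_c$ in which the clusters are not described. The purpose of this paper is to show that the interval reduces to the point $\alpha_c$. Let $B(L)=[-L,L]^d\cap\Z^d$, let $\partial B(L)$ be its inner boundary, and identify a configuration $\xi$ with its set of open sites. The \emph{local uniqueness} event is
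\[
\LU(L):=\left\{\begin{array}{c}\xi\cap B(L)\text{ has a cluster of diameter at least }L/2,\text{ and all its clusters}\\ \text{of diameter at least }L/10\text{ are connected to each other in }\xi\cap B(2L)\end{array}\right\}.
\]
Our main result is the following.

\begin{theorem}\label{thm_main}
Let $d\ge3$, $\mathsf R\ge1$ and $\alpha\in(0,1)\setminus\{\alpha_c\}$. There exists $\rho>0$ such that, for all large $L$,
\begin{align}
\mu_\alpha\big(0\lr\partial B(L)\big)&\le\exp\{-L^\rho\}&&\text{if }\alpha<\alpha_c,\label{eq_sub}\\
\mu_\alpha\big(\LU(L)\big)&\ge1-\exp\{-L^\rho\}&&\text{if }\alpha>\alpha_c.\label{eq_super}
\end{align}
\end{theorem}

\begin{corollary}\label{cor_main}
For every $\alpha>\alpha_c$ there is $\mu_\alpha$-a.s.\ exactly one infinite cluster. For every $\alpha\ne\alpha_c$ there exists $\rho>0$ such that $\mu_\alpha(0\lr\partial B(L),\,0\nlr\infty)\le\exp\{-L^\rho\}$ for all large $L$.
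\end{corollary}

The proof rests on the differential inequality of Proposition~\ref{prop_diff}. A first consequence of that inequality is a comparison with finite-range measures. We write $\mathcal G_\Lambda$ for the set of events that depend only on the sites of $\Lambda$.

\begin{theorem}\label{thm_compare}
Let $d\ge3$ and $\mathsf R\ge1$. There exists $\gamma>0$ such that the following holds for all large $\tau$. There are translation-invariant measures $\nu^\tau_\alpha$, $\alpha\in(0,1)$, under which sets at distance greater than $2\lceil\tau^2\rceil$ are independent, and which satisfy
\[
\mu_\alpha(E)\le\nu^\tau_\beta(E)+|\Lambda|e^{-\tau^\gamma}\qquad\text{and}\qquad\nu^\tau_\alpha(E)\le\mu_\beta(E)+|\Lambda|e^{-\tau^\gamma}
\]
for all finite $\Lambda$, all increasing $E\in\mathcal G_\Lambda$ and all $\alpha,\beta\in(0,1)$ with $\beta\ge\alpha+\tau^{-\gamma}$.
\end{theorem}

In particular, let $E_1\in\mathcal G_{\Lambda_1}$ and $E_2\in\mathcal G_{\Lambda_2}$ be increasing, with $\mathrm{dist}(\Lambda_1,\Lambda_2)>2\lceil\tau^2\rceil$. For $\beta\ge\alpha+2\tau^{-\gamma}$ we obtain the decorrelation inequality
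\begin{equation}\label{eq_decor}
\mu_\alpha(E_1\cap E_2)\le\mu_\beta(E_1)\,\mu_\beta(E_2)+2|\Lambda_1\cup\Lambda_2|\,e^{-\tau^\gamma}.
\end{equation}

Theorem~\ref{thm_main} does not assume that $0<\alpha_c<1$, and we do not decide this in the cases left open in~\cite{RV17a}. The exponent $\rho$ may depend on $\alpha$. The proof uses positive association, so it does not cover the model with stirring.

\subsection{Related work and organization of the paper}
For Bernoulli percolation, the two halves of Theorem~\ref{thm_main} correspond to the theorems of Menshikov~\cite{Men86} and Aizenman and Barsky~\cite{AB87}, and of Grimmett and Marstrand~\cite{GM90}. For level sets of the Gaussian free field, the analogous result is due to Duminil-Copin, Goswami, Rodriguez and Severo~\cite{DGRS23}, who list the voter model among the strongly correlated systems for which the question arises. Later work treats the vacant set of random interlacements~\cite{DGRST23,GRS25} and the subcritical phase of other Gaussian fields~\cite{Mui24}. To our knowledge, neither half was known for the voter model, for any $d\ge3$ and $\mathsf R$.

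We take from~\cite{DGRS23} the overall plan. If there were an interval of densities in which neither connection nor disconnection is very unlikely, one could interpolate to a finite-range model with the same property, and no such model exists. For the free field, the interpolation uses a decomposition into a sum of independent finite-range fields. The voter model has no such decomposition. We instead stop the dual random walks after a long time and give them fresh opinions. The key observation is that whether a walk is pivotal does not depend on its future. Averaging over that future shows that the opinion it would have received is nearly Bernoulli($\alpha$) anyway.

Earlier decorrelation bounds~\cite{RV17b,ASSV24} compare the stationary measure with a product measure, and are effective for large range or fast stirring. Closer in spirit to Theorem~\ref{thm_compare} is the work of Sly and Zhang~\cite{SZ22}, who couple the laws of the voter model at successive large times to show that $\mu_\alpha$ is a factor of i.i.d. They control the density of disagreements, whereas we need a monotone comparison. Other borrowed arguments are credited where they are used.

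Section~\ref{sec_prelim} introduces the voter model with delayed noise and its truncations. Section~\ref{sec_decor} proves the differential inequality and Theorem~\ref{thm_compare}. In Section~\ref{sec_sub} we define an auxiliary threshold $\alpha_*$ and prove~\eqref{eq_sub} for $\alpha<\alpha_*$. Section~\ref{sec_interp} carries out the interpolation, and shows that disconnection is unlikely for $\alpha>\alpha_*$. In Section~\ref{sec_super} we deduce~\eqref{eq_super} for $\alpha>\alpha_*$, and with it $\alpha_*=\alpha_c$. The Appendix treats the finite-range model.

\section{Preliminaries}\label{sec_prelim}

\subsection{The model}
We write $|x|$ for the $\ell^\infty$-norm, which is used for all distances and diameters. We set $B(x,r)=x+B(r)$ and $\partial B(x,r)=\{y:|y-x|=r\}$, and call the latter set a \emph{sphere}. Paths and connected sets refer to nearest neighbours, while $*$-connected sets refer to the relation $|x-y|=1$. We write $A\lr A'$ if an open path joins a site of $A$ to a site of $A'$. A \emph{sprinkling of density $\eta$} is an independent set containing each site independently with probability $\eta$. Unless stated otherwise, positive constants $c,C$ depend only on $d$ and $\mathsf R$, and may change from line to line.

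\medskip
\noindent\textbf{Duality.} Let $p(x,\cdot)$ be uniform on $\{y:0<|y-x|_1\le\mathsf R\}$, and let $(Y^z_t)$, $z\in\Z^d$, be coalescing random walks with jump rates $p$. We obtain a sample of $\mu_\alpha$ by grouping the sites whose walks eventually coalesce and giving the groups independent Bernoulli($\alpha$) opinions~\cite{Lig85}. We need two known estimates.

\begin{lemma}\label{lem_crw}
For $t\ge1$, $k\ge1$ and distinct sites $x_1,\dots,x_k$, the sets $A_i=\{z:Y^z_t=x_i\}$ satisfy
\[
\Prob(A_1,\dots,A_k\text{ are all non-empty})\le(C/t)^k\qquad\text{and}\qquad\E\binom{|A_1|}{k}\le t^{k-1}.
\]
\end{lemma}
\begin{proof}
For $k=1$, the first bound is the density estimate for coalescing walks in $d\ge3$; see~\cite{BG80}, and~\cite{BK02} for general kernels. The case $k\ge2$ is a negative correlation property~\cite{Arr81,BK02}, for which we include a proof. By time reversal, the $A_i$ are distributed as the sets $A_i(t)$ of voters who have inherited at time $t$ the initial opinion of $x_i$. The martingale $M_i(s)=\Prob(A_i(t)\ne\varnothing\mid A_i(s))$ is an increasing function of $A_i(s)$. An update enlarges at most one of the sets and shrinks at most one. Hence $\Delta\prod_iM_i\le\sum_i\Delta M_i\prod_{j\ne i}M_j$ at each jump, and $\prod_iM_i$ is a supermartingale. Comparing its means at times $0$ and $t$ gives the first bound.

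The size $n=|A_1(s)|$ jumps by $\pm1$ at equal rates, each at most $n$. Since
\[
n\Big[\tbinom{n+1}k+\tbinom{n-1}k-2\tbinom nk\Big]=(k-1)\tbinom n{k-1},
\]
the second bound follows by induction on $k$.
\end{proof}

\subsection{The voter model with delayed noise}
From now on $\alpha\in(0,1)$, and $\tau$ is larger than a constant depending only on $d$ and $\mathsf R$. Set
\[
\lambda_\tau(s):=\tau^{-3d}+\Big(\frac1\tau-\frac1s\Big)_+,\qquad\ell:=\lceil\tau^2\rceil.
\]
Consider the following dynamics on the time interval $(-\infty,0]$. At time $-s$, the site $x$ copies $y$ at rate $p(x,y)\one\{s\ge1\}$, and is reset to a fresh Bernoulli($\alpha$) value at rate $\lambda_\tau(s)$. Let $\mu^\tau_\alpha$ be the law at time $0$. The second term of $\lambda_\tau$ removes the long-range dependence, and the first provides finite energy. We use two constructions of this measure. In both, the randomness attached to a site is called its \emph{column}, and the columns are i.i.d.

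\medskip
\noindent\textbf{Backward construction.} The column of $x$ consists of Poisson \emph{arrows} to each $y$, at rate $p(x,y)$ on $[1,\infty)$, and Poisson \emph{stops} at rate $\lambda_\tau(s)$ on $[0,\infty)$. Each stop has an independent Bernoulli($\alpha$) \emph{colour}. The \emph{lineage} of $x$ starts at $(x,0)$ and follows the arrows until it first meets a stop. The colour of that stop is $\xi(x)$. As $\sup_s\lambda_\tau(s)\to0$, the partition of a finite set according to these stops converges in law to its partition by the coalescing walks. So $\mu^\tau_\alpha(E)\to\mu_\alpha(E)$ as $\tau\to\infty$ for local events $E$, uniformly in $\alpha$.

The \emph{size} of the lineage of $x$ is the least integer $r$ such that it lies in $B(x,r)\times[0,r]$. We have $\lambda_\tau(s)\ge1/(2\tau)$ for $s\ge2\tau$. A lineage of size greater than $r$ either survives until time $r/(10\mathsf R)$, or jumps more than $r/\mathsf R$ times before then. Therefore
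\begin{equation}\label{eq_tail}
\Prob(\text{size}>r)\le Ce^{-cr/\tau}\le\exp\{-r^{1/3}\},\qquad r\ge\ell.
\end{equation}
The same bound holds for the displacement of a lineage started at any later time.

\medskip
\noindent\textbf{Monotone construction.} Now the column of $x$ consists of Poisson \emph{marks}. At time $-s$ they act as follows.
\begin{itemize}
\item \emph{Positive marks} replace $\xi(x)$ by $\xi(x)\vee\xi(y)$ at rate $p(x,y)\one\{s\ge1\}$, and by $1$ at rate $\alpha\lambda_\tau(s)$.
\item \emph{Negative marks} replace $\xi(x)$ by $\xi(x)\wedge\xi(y)$ at rate $p(x,y)\one\{s\ge1\}$, and by $0$ at rate $(1-\alpha)\lambda_\tau(s)$.
\end{itemize}
The flip rates are the same as before. For $i\in\{0,1\}$, let $\xi^i_r(x)$ be the state of $x$ at time $0$ when the dynamics runs in $B(x,r)\times[-r,0]$ with initial and boundary condition $i$. Then $\xi^0_r\le\xi^0_{r+1}\le\xi^1_{r+1}\le\xi^1_r$. By duality,
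\[
\Prob\big(\xi^0_r(x)\ne\xi^1_r(x)\big)=\E\,\xi^1_r(x)-\E\,\xi^0_r(x)=\Prob(\text{size}>r).
\]
So the two sequences have a common limit $\xi_\infty$. Its law is $\mu^\tau_\alpha$, because the dynamics in any larger space-time box gives a value between $\xi^0_r(x)$ and $\xi^1_r(x)$.

\medskip
\noindent\textbf{Truncation.} Given $u\in[0,1]$, add an independent Bernoulli($u$) variable $\chi_x$ to each column of the monotone construction. Set $\xi(x)=\xi^0_\ell(x)$ if $\chi_x=1$, and $\xi(x)=\xi_\infty(x)$ otherwise. We denote the resulting measure by $\Prob^{\tau,u}_\alpha$. For $u=0$ the law of $\xi$ is $\mu^\tau_\alpha$. For $u=1$ we call it $\nu^\tau_\alpha$. In that case $\xi(x)$ depends only on the columns in $B(x,\ell)$.

For $r\ge\ell$, let $U_{x,r}$ be the event $\{\xi^0_r(x)=\xi^1_r(x)\}$. In the backward construction, let it be the event that the lineage of $x$ has size at most $r$. In both cases
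\begin{equation}\label{eq_U}
\begin{gathered}
\Prob(U_{x,r}^c)\le\exp\{-r^{1/3}\},\text{ and the columns in }B(x,r)\\
\text{determine both }U_{x,r}\text{ and the value of }\xi(x)\text{ on }U_{x,r}.
\end{gathered}
\end{equation}

A set $A$ is \emph{pivotal} for an increasing event $E$ if $\xi\cup A\in E$ and $\xi\setminus A\notin E$. Supersets of pivotal sets are pivotal. In the monotone construction, let $\Inf_x(E)$ be the probability that resampling the column of $x$ changes $\one_E$.

\begin{lemma}\label{lem_props}
Under $\Prob^{\tau,u}_\alpha$ the following hold.
\begin{itemize}
\item[\textbf{(A)}] The law of $\xi$ is invariant under lattice symmetries and stochastically increasing in $\alpha$. It satisfies the FKG inequality, also conditionally on any set of columns.
\item[\textbf{(B)}] The law of $\xi$ has uniform finite energy. The union of $\xi$ and a sprinkling of density $\eta$ is stochastically dominated by the law with parameter $\alpha+2\tau^{3d}\eta$, if this is less than $1$.
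\item[\textbf{(C)}] If $E$ is local and increasing, then $\Prob^{\tau,u}_\alpha(E)$ is continuously differentiable in $(u,\alpha)$, and $\sum_x\Inf_x(E)\le C\tau^{3d}\,\partial_\alpha\Prob^{\tau,u}_\alpha(E)$.
\end{itemize}
\end{lemma}
\begin{proof}
We use the Harris inequality, Russo's formula and the Poincar\'e inequality for Poisson processes; see~\cite[Chapters 18--20]{LP17}. The field $\xi$ is increasing in the positive marks, and decreasing in the negative marks and in $\chi$. This gives \textbf{(A)}.

During $[-1,0]$, the only effect of the marks is to overwrite each site independently by a Bernoulli($\alpha$) value, with probability $q=1-\exp\{-\tau^{-3d}\}\ge\tau^{-3d}/2$. This gives finite energy. If we then add a sprinkling, a site is forced open with probability at most $q\alpha+\eta$, and forced closed with probability at least $q(1-\alpha)-\eta$. This proves \textbf{(B)}.

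For \textbf{(C)}, note that the probability is a polynomial in $u$. Let $f_r$ be $\one_E$ computed with $\xi^0_r$ in place of $\xi_\infty$. The difference $f_{r+1}-f_r$ depends on marks of total intensity $O(r^{d+1})$, and is non-zero with probability $O(\exp\{-r^{1/3}\})$. By Cauchy--Schwarz, the $\alpha$-derivatives of its mean are summable in $r$, locally uniformly. This proves the regularity.

Let $a^i_{x,s}$ be the probability that adding a mark which sets $x$ to $i$ at time $-s$ changes $\one_E$, and let $a_{x,s}=a^0_{x,s}+a^1_{x,s}$. Russo's formula in bounded space-time windows and monotonicity give
\[
\partial_\alpha\Prob^{\tau,u}_\alpha(E)\ge\sum_x\int_0^\infty\lambda_\tau(s)\,a_{x,s}\,\mathrm ds.
\]
No positive mark has a greater effect than setting $x$ to $1$, and no negative mark has a greater effect than setting it to $0$. We resample first the marks at $x$ and then $\chi_x$, and get from the Poincar\'e inequality that
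\[
\Inf_x(E)\le2\int_0^\infty(1+\lambda_\tau(s))\,a_{x,s}\,\mathrm ds+\Prob(x\text{ is pivotal}).
\]
Marks at $x$ during $[-1,0]$ affect only $\xi(x)$, so $a_{x,s}\ge\frac12\Prob(x\text{ is pivotal})$ for $s\le1$. Since $\lambda_\tau\ge\tau^{-3d}$, the claim follows.
\end{proof}

\subsection{Pivotal boxes}
Let $\gamma\in(0,1/4]$ be a constant, whose value is fixed in Section~\ref{sec_decor}, and let $\mathcal D=\{\ell,2\ell,4\ell,\dots\}$. For a local increasing event $E$, define
\[
\Piv(r):=\sum_{x\in\Z^d}\Prob^{\tau,u}_\alpha\big(B(x,r)\text{ is pivotal}\big),\qquad\Err:=\sum_{r\in\mathcal D}e^{-r^\gamma}\,\Piv(r).
\]
These quantities depend only on the law of $\xi$. The next lemma shows that they control the probability of being pivotal near a rare defect. In either construction, let
\[
M_x(r):=\sup_G\Prob\big(B(x,r)\text{ is pivotal}\mid G\big),
\]
where $G$ ranges over events of positive probability determined by the columns in $B(x,r)$.

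\begin{lemma}\label{lem_rare}
We have $\sum_x\sum_{r\in\mathcal D}e^{-(2r)^\gamma}M_x(r)\le2\,\Err$.
\end{lemma}
\begin{proof}
Fix $x$, $r$ and $G$. Let $\xi'$ be the configuration obtained by resampling the columns in $B(x,r)$. It is independent of $G$. If $B(x,r)$ is pivotal in $\xi$ and $\xi=\xi'$ outside $B(x,2r)$, then $B(x,2r)$ is pivotal in $\xi'$.

If $\xi$ and $\xi'$ differ outside $B(x,2r)$, then by~\eqref{eq_U} there is $s\in\mathcal D$, $s\ge2r$, such that $U_{y,s/2}$ fails for some $y$ with $s<|y-x|\le2s$. For given $s$, this event is determined by the columns in $B(x,4s)\setminus B(x,r)$, so it is independent of $G$. Hence
\[
M_x(r)\le\Prob\big(B(x,2r)\text{ is pivotal}\big)+\sum_{s\in\mathcal D}Cs^de^{-(s/2)^{1/3}}M_x(4s).
\]
For large $\tau$ we have $Cs^de^{-(s/2)^{1/3}}\le\frac12e^{-(8s)^\gamma}$ on $\mathcal D$, and $\sum_{r\in\mathcal D}e^{-(2r)^\gamma}\le1$. Multiply by $e^{-(2r)^\gamma}$ and sum over $r$. The last term is at most half of the left-hand side, which is finite. It remains to sum over $x$.
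\end{proof}

\section{Decorrelation inequality}\label{sec_decor}
The main result of this section says that a change of the delay $\tau$ is worth less than an integrable change of density.

\begin{proposition}\label{prop_diff}
There exists $\gamma\in(0,1/4]$ such that the following holds for large $\tau$. For every local increasing event $E$, the function $F=\Prob^{\tau,u}_\alpha(E)$ satisfies
\begin{align}
|\partial_\tau F|&\le\tau^{-1-2\gamma}\,\partial_\alpha F+\Err&&\text{for }u=0,\label{eq_dtau}\\
|\partial_uF|&\le\Err&&\text{for }u\in[0,1].\label{eq_du}
\end{align}
\end{proposition}

Before proving the proposition, we deduce the comparison theorem. Set
\begin{equation}\label{eq_eps}
\varepsilon(t):=\int_t^\infty2v^{-1-2\gamma}\,\mathrm dv,
\end{equation}
so that $\varepsilon(t)\le t^{-\gamma}$ for large $t$.

\begin{proof}[Proof of Theorem~\ref{thm_compare}]
We have $\Piv(r)\le|\Lambda||B(r)|$, so $\Err\le|\Lambda|\exp\{-t^{2\gamma}/2\}$ when the delay is $t$. By~\eqref{eq_dtau}, the derivative of $t\mapsto\mu^t_{\alpha+\varepsilon(t)}(E)$ is at most $\Err$, and that of $t\mapsto\mu^t_{\beta-\varepsilon(t)}(E)$ is at least $-\Err$. Integrate over $t\in[\tau,\infty)$, then integrate~\eqref{eq_du} over $u\in[0,1]$, and use monotonicity in the density.
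\end{proof}

\subsection{The bias of a lineage}
We work in the backward construction, and follow only the lineages of the sites of a finite set $\Lambda$. Let $\Xi_s$ be the set of positions at time $s$ of those not yet stopped. For $x\in\Xi_s$, let $A(x,s)\subseteq\Lambda$ be the set of sites whose lineages pass through $(x,s)$, and let $\sigma(x,s)$ be their common colour.

Start from $(x,s)$ an independent \emph{auxiliary walk} with the law of a lineage: at time $t$ it jumps with rates $p\,\one\{t\ge1\}$ and is killed at rate $\lambda_\tau(t)$. Suppose that before being killed it meets, at the same site and time, a lineage that is in $\Xi_s\setminus\{x\}$ at time $s$. It then scores $\sigma-\alpha$, where $\sigma$ is the colour of the first such lineage. Otherwise it scores $0$. The \emph{bias} $\phi^\Lambda(x,s)\in[-1,1]$ is the score averaged over the auxiliary walk only.

Let $\mathcal H_{x,s}$ be generated by the columns up to time $s$, together with the paths and colours of the lineages that are in $\Xi_s\setminus\{x\}$ at time $s$. Given $\mathcal H_{x,s}$, the arrows and stops after time $s$ that lie off these lineages are still Poisson. So the lineage through $(x,s)$ moves as an auxiliary walk until it meets one of them, and it gets a fresh colour if it is stopped first. Hence
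\begin{equation}\label{eq_bias}
\E\big[\sigma(x,s)-\alpha\mid\mathcal H_{x,s}\big]=\phi^\Lambda(x,s)\qquad\text{on }\{x\in\Xi_s\}.
\end{equation}

The \emph{family} $A_z$ of $z\in\Lambda$ is the set of sites of $\Lambda$ whose lineages end at the same stop as that of $z$. Its \emph{tree} $T_z$ is the union of these lineages, a subset of space-time. Define
\[
Z^\Lambda_z:=\int_0^\infty|\partial_\tau\lambda_\tau(s)|\sum_{x:\,(x,s)\in T_z}|\phi^\Lambda(x,s)|\,\mathrm ds,
\]
and note that $|\partial_\tau\lambda_\tau(s)|=3d\,\tau^{-3d-1}+\tau^{-2}\one\{s>\tau\}$.

\begin{lemma}\label{lem_flat}
There exists $\gamma_0\in(0,1)$ such that, for large $\tau$ and $z\in\Lambda\subseteq B(z,10\ell)$,
\[
\Prob\big(Z^\Lambda_z>\tau^{-1-\gamma_0}\big)\le\exp\{-\tau^{\gamma_0}\}.
\]
\end{lemma}

We set $\gamma:=\gamma_0/4$. We first show how the lemma gives the proposition.

\begin{proof}[Proof of Proposition~\ref{prop_diff}]
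Russo's formula for the variables $\chi_x$ gives
\[
|\partial_uF|\le\sum_x\Prob\big(x\text{ is pivotal},\,U_{x,\ell}^c\big)\le e^{-\ell^{1/3}}\sum_xM_x(\ell).
\]
So~\eqref{eq_du} follows from Lemma~\ref{lem_rare}.

Now let $u=0$ and $E\in\mathcal G_\Lambda$. Given the arrows and the positions of the stops, the families have independent colours. Hence
\begin{equation}\label{eq_russo}
\partial_\alpha F=\E[\text{number of pivotal families}].
\end{equation}
An extra stop at $(x,s)$, with $x\in\Xi_s$, gives $A(x,s)$ a fresh colour and changes nothing else in $\Lambda$. The lineages form a Markov chain with bounded rates, and its absorption time has an exponential tail. So the perturbation formula for the rate of stops applies, and gives
\[
\partial_\tau F=\int_0^\infty\partial_\tau\lambda_\tau(s)\,\E\Big[\sum_{x\in\Xi_s}\one\{A(x,s)\text{ is pivotal}\}\,\big(\alpha-\sigma(x,s)\big)\Big]\mathrm ds.
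\]
The indicator is $\mathcal H_{x,s}$-measurable. By~\eqref{eq_bias}, we may therefore replace $\alpha-\sigma(x,s)$ by $-\phi^\Lambda(x,s)$. If $A(x,s)$ is pivotal, so is the family that contains it. Thus $|\partial_\tau F|$ is at most the expected sum of $Z^\Lambda_z$ over the pivotal families, with one $z$ taken from each. With~\eqref{eq_russo} we get
\begin{equation}\label{eq_split}
|\partial_\tau F|\le\tau^{-1-2\gamma}\partial_\alpha F+\sum_{z\in\Lambda}\E\big[Z^\Lambda_z\,\one\{Z^\Lambda_z>\tau^{-1-2\gamma},\ A_z\text{ is pivotal}\}\big].
\end{equation}

It remains to localize the last term. Fix $z$, and call $r\in\mathcal D$ \emph{exceptional} if some site of $B(z,100r)$ has a lineage of size greater than $r$. This event is determined by the columns in $B(z,128r)$, and has probability at most $Cr^d\exp\{-r^{1/3}\}$. Let $r_z$ be the least element of $\mathcal D$ such that no $r\ge r_z$ is exceptional. The lineage of every $y$ then has size at most $\max\{r_z,|y-z|/50\}$. It follows that
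\[
A_z\subseteq B(z,2r_z)\qquad\text{and}\qquad Z^\Lambda_z\le Cr_z^{d+1}.
\]
If $r_z=2r$ with $r\in\mathcal D$, then $r$ is exceptional. So this case contributes at most $Cr^{2d+1}\exp\{-r^{1/3}\}M_z(128r)$ to the expectation in~\eqref{eq_split}.

If $r_z=\ell$, let $\Lambda'=\Lambda\cap B(z,10\ell)$. The tree $T_z$ is the same for $\Lambda$ and $\Lambda'$, and it lies in $B(z,3\ell)\times[0,\ell]$. No lineage from $\Lambda\setminus\Lambda'$ enters $B(z,5\ell)$. By~\eqref{eq_tail} for the auxiliary walk, $|\phi^\Lambda-\phi^{\Lambda'}|\le2\exp\{-\ell^{1/3}\}$ on $T_z$. So in this case $Z^\Lambda_z>\tau^{-1-2\gamma}$ implies the event
\[
\big\{\text{all lineages from }\Lambda'\text{ have size at most }\ell,\text{ and }Z^{\Lambda'}_z>\tau^{-1-\gamma_0}\big\},
\]
which is determined by the columns in $B(z,16\ell)$. By Lemma~\ref{lem_flat}, this case contributes at most $C\ell^{d+1}\exp\{-\tau^{\gamma_0}\}M_z(16\ell)$.

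Since $\gamma=\gamma_0/4$, the contributions add up to at most $\frac12\sum_{r\in\mathcal D}e^{-(2r)^\gamma}M_z(r)$ for large $\tau$. Lemma~\ref{lem_rare} now gives~\eqref{eq_dtau}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem_flat}}
Put $a=\tau^{1/(2d+4)}$ and $m=a^{1/100}$. We say that an event holds \emph{typically} if it fails with probability at most $\exp\{-\tau^c\}$. This notion is stable under intersections of $\tau^C$ events. For $y\in\Lambda$, let $Y^y$ be the walk that follows the arrows from $(y,0)$ and ignores the stops. Let $\widehat\Xi_s=\{Y^y_s:y\in\Lambda\}$, which contains $\Xi_s$.

\medskip
\noindent\textbf{Step 1: lifetimes and speeds.} We have $|\Lambda|\le C\tau^{2d}$. By Poisson tail bounds, typically every lineage is stopped before time $m\tau$, and no walk $Y^y$ jumps more than $m$ times in any unit interval contained in $[0,m\tau]$.

\medskip
\noindent\textbf{Step 2: trees have few branches after time $\tau$.} Typically, no more than $m^2$ sites of $\widehat\Xi_\tau$ lead to a common site at time $m\tau$. To see this, let $D_w$ be the set of sites from which the arrows in $[\tau,m\tau]$ lead to $w$. It is independent of $\widehat\Xi_\tau$. By the two bounds of Lemma~\ref{lem_crw}, the number $N=|D_w\cap\widehat\Xi_\tau|$ satisfies
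\[
\E\binom Nk\le(C/\tau)^k(m\tau)^{k-1}\le(Cm)^k,\qquad k\ge1.
\]
Hence $\E(1+1/(2Cm))^N\le2$ and $\Prob(N>m^2)\le2e^{-cm}$. By Step 1, only $\tau^C$ sites $w$ need to be considered.

\medskip
\noindent\textbf{Step 3: walks are usually isolated.} Call $(x,s)$ \emph{crowded} if $\widehat\Xi_s\setminus\{x\}$ meets $B(x,a)$. We claim that typically each $Y^y$ is crowded for a total time at most $2m^3\sqrt\tau$ during $[\tau,m\tau]$.

Let $s_1$ be the first time after $\tau$ at which $Y^y$ is crowded, and $s_{j+1}$ the first such time after $s_j+a^2$. Trial $j$ succeeds if $s_j=\infty$, or if $Y^y$ coalesces with another walk during $(s_j,s_j+a^2]$. By the local central limit theorem, each trial succeeds with conditional probability at least $ca^{-d}$. So typically more than $m^2$ of the first $J=\lceil m^3a^d\rceil$ trials succeed. If the crowded time exceeds $Ja^2$, these trials all end before $m\tau$. Each success then adds a site of $\widehat\Xi_\tau$ to those leading to $Y^y_{m\tau}$, which contradicts Step 2. Finally, $Ja^2\le2m^3\sqrt\tau$.

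\medskip
\noindent\textbf{Step 4: isolated points have small bias.} Condition on the arrows and the positions of the stops, and assume the conclusions of Steps 1--3. Let $(x,s)\in T_z$ be an uncrowded point with $s>\tau$. Then
\[
\phi^\Lambda(x,s)=\sum_bH(b)\,(\sigma_b-\alpha),
\]
where $b$ ranges over stops, $\sigma_b$ is the colour of $b$, and $H(b)$ is the probability that the first lineage met by the auxiliary walk ends at $b$. The weights do not depend on the colours, and their sum is at most $1$.

Fix a lineage that is in $\Xi_s\setminus\{x\}$ at time $s$. Up to time $s+\lceil\sqrt a\rceil$ it moves by at most $Cm\sqrt a\le a/2$. The auxiliary walk moves by $a/2$ in this time with probability at most $Ca^{-1/2}$. During a later interval $[s+n,s+n+1]$ the lineage visits at most $m+1$ sites. The auxiliary walk visits each of them in that interval with probability at most $Cn^{-d/2}$. As $d\ge3$, the two meet with probability at most $Cma^{-1/4}$.

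By Step 2, at most $m^2$ sites of $\Xi_s$ lead to any one stop. Therefore
\[
\sum_bH(b)^2\le\max_bH(b)\le Cm^3a^{-1/4}=Cm^{-22}.
\]
By Hoeffding's inequality, $|\phi^\Lambda(x,s)|>m^{-10}$ has conditional probability at most $2e^{-cm^2}$.

\medskip
\noindent\textbf{Step 5: conclusion.} The part of $T_z$ after time $\tau$ is covered by $m^2$ of the walks. So it has length at most $m^3\tau$, and its crowded part has length at most $2m^5\sqrt\tau$. By Step 4, Fubini's theorem and Markov's inequality, its uncrowded points with $|\phi^\Lambda|>m^{-10}$ typically have total length at most $1$. The whole tree has length at most $|\Lambda|m\tau$. Hence, typically,
\[
Z^\Lambda_z\le\tau^{-2}\big(m^{-7}\tau+2m^5\sqrt\tau+1\big)+3d\,\tau^{-3d-1}|\Lambda|m\tau\le2m^{-7}\tau^{-1}.
\]
Since $m$ is a positive power of $\tau$, this proves the lemma. \qed

\section{Proof of Theorem~\ref{thm_main}: Decay for $\alpha$ below $\alpha_*$}\label{sec_sub}
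Define
\[
q_r(\alpha):=\mu_\alpha\big(B(r)\lr\partial B(2r)\big),\qquad\alpha_*:=\sup\Big\{\alpha\in[0,1]:\liminf_{r\to\infty}q_r(\alpha)=0\Big\}.
\]

\begin{proposition}\label{prop_sub}
The bound~\eqref{eq_sub} holds for every $\alpha<\alpha_*$. In particular, $\alpha_*\le\alpha_c$.
\end{proposition}
\begin{proof}
This is a standard renormalization. An open path from $B(20r)$ to $\partial B(40r)$ joins $B(x,r)$ to $\partial B(x,2r)$ for some $x\in r\Z^d\cap\partial B(20r)$, and also for some $x\in r\Z^d\cap\partial B(40r)$. There is a bounded number of choices. So~\eqref{eq_decor} with $\tau=\sqrt r$ gives a constant $C_1$ such that, for large $r$,
\[
q_{20r}\big(\beta-2r^{-\gamma/2}\big)\le C_1\big(q_r(\beta)^2+\exp\{-r^{\gamma/3}\}\big).
\]
Fix $\beta_0\in(\alpha,\alpha_*)$. Put $r_k=20^kr_0$, $\beta_{k+1}=\beta_k-2r_k^{-\gamma/2}$ and $\vartheta=20^{\gamma/3}\in(1,2)$. Choose $r_0$ large, with $C_1q_{r_0}(\beta_0)\le1/(2e)$ and $\beta_k\ge\alpha$ for all $k$. By induction, $C_1q_{r_k}(\beta_k)\le\frac12\exp\{-\vartheta^k\}$. Since $\mu_\alpha(0\lr\partial B(L))\le q_{r_k}(\beta_k)$ for $L\ge2r_k$, the result follows.
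\end{proof}

\section{Interpolation and a disconnection estimate}\label{sec_interp}
Fix the constant $K:=10d/\gamma+7$, and for an integer $r\ge2$ write
\[
\widehat r:=\big\lceil\exp\{(\log r)^K\}\big\rceil.
\]
This grows faster than every power of $r$, and more slowly than every $\exp\{r^c\}$. The aim of the section is the following estimate.

\begin{proposition}\label{prop_disc}
If $\alpha\in(\alpha_*,1)$, then $\mu_\alpha(B(r)\nlr\partial B(\widehat r))\le2\,\widehat r^{\,-2d}$ for infinitely many $r$.
\end{proposition}

We derive it from the sharpness of the finite-range model, which is proved in the Appendix.

\begin{proposition}\label{prop_finite}
Fix $\tau$ large and $0<\alpha<\beta<1$. Then at least one of $\nu^\tau_\alpha(0\lr\partial B(n))$ and $\nu^\tau_\beta(B(n)\nlr\infty)$ decays exponentially in $n$.
\end{proposition}

For a measure $\Prob=\Prob^{\tau,u}_\alpha$, consider the conditions
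\[
(\mathrm C_r):\ \Prob\big(B(r)\lr\partial B(2r)\big)\ge1/r,\qquad\quad(\mathrm D_r):\ \Prob\big(B(r)\nlr\partial B(\widehat r)\big)\ge\widehat r^{\,-2d}.
\]
We will see that they allow us to absorb $\Err$ into $\partial_\alpha F$. The first step is a reflection argument, as in~\cite{Cerf15}.

\begin{lemma}\label{lem_twopoint}
If $(\mathrm C_r)$ holds, then $\Prob(v\lr w\text{ in }B(6r))\ge r^{-C}$ for all $v,w\in B(3r)$.
\end{lemma}
\begin{proof}
A union bound gives $\Prob(0\lr\partial B(r))\ge r^{-C}$. In particular, each site is open with probability at least $r^{-C}$. By symmetry, for each $n\le r$ there is a site $y$ with first coordinate $n$ such that $\Prob(0\lr y\text{ in }B(n))\ge r^{-C}$. Reflection in the hyperplane $\{x_1=n\}$ and FKG give $\Prob(0\lr2ne_1\text{ in }B(3r))\ge r^{-C}$. We can go from $v$ to $w$ inside $B(3r)$ by a bounded number of unit steps and of such steps in coordinate directions. Apply FKG once more.
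\end{proof}

\begin{lemma}\label{lem_absorb}
Let $E=\{B(a)\lr\partial B(b)\}$ with $b\ge2a\ge2$, and let $F=\Prob^{\tau,u}_\alpha(E)$. Suppose that $(\mathrm C_r)$ and $(\mathrm D_r)$ hold for all $r$ with $\ell\le r\le(\log b)^{2/\gamma}$. Then
\[
\Err\le\tau^{-2}\big(\partial_\alpha F+b^{-2d}\big).
\]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq_surgery}
\Piv(r)\le\widehat r^{\,C}\,\partial_\alpha F\qquad\text{for }\ell\le r\le(\log b)^{2/\gamma}.
\end{equation}
For such $r$ we have $b\ge\exp\{r^{\gamma/2}\}\ge10\widehat r$. Fix $x$ and write $B=B(x,r)$. In the monotone construction, let $\mathcal F$ be generated by the columns outside $B(x,2\widehat r)$, and let $\Pi=\Prob(B\text{ is pivotal}\mid\mathcal F)$. By~\eqref{eq_U},
\begin{equation}\label{eq_cond}
\Prob(G\mid\mathcal F)\ge\Prob(G)-|B(\widehat r)|\exp\{-\widehat r^{\,1/3}\}\qquad\text{for all }G\in\mathcal G_{B(x,\widehat r)}.
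\end{equation}

A path realizing $E$ has diameter at least $5\widehat r$. So $E$ fails if $\xi\setminus B\notin E$ and $B\nlr\partial B(x,\widehat r)$. Both events are decreasing. The conditional FKG inequality, $(\mathrm D_r)$ and~\eqref{eq_cond} give
\[
\Prob(E^c\mid\mathcal F)\ge\tfrac12\,\widehat r^{\,-2d}\,\Pi.
\]
For $v,w\in B(x,r+1)$, define the increasing event
\[
E_{v,w}=\{v\in B(a)\text{ or }v\lr B(a)\}\cap\{w\in\partial B(b)\text{ or }w\lr\partial B(b)\}.
\]
If $B$ is pivotal, some $E_{v,w}$ occurs: consider the first and last visits to $B$ of a crossing in $\xi\cup B$. Moreover $E_{v,w}\cap\{v\lr w\}\subseteq E$. Choose the pair with the largest conditional probability. The conditional FKG inequality, Lemma~\ref{lem_twopoint} and~\eqref{eq_cond} give
\[
\Prob(E\mid\mathcal F)\ge r^{-C}\,\Pi.
\]
One of $E$ and $E^c$ has conditional probability at least $1/2$, so $\Pi\le\widehat r^{\,C}\,\mathrm{Var}(\one_E\mid\mathcal F)$. By the Efron--Stein inequality,
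\[
\Prob(B\text{ is pivotal})\le\widehat r^{\,C}\sum_{y\in B(x,2\widehat r)}\Inf_y(E).
\]
Summing over $x$, and using Lemma~\ref{lem_props}\textbf{(C)} and $\tau\le r$, we obtain~\eqref{eq_surgery}.

For $r>(\log b)^{2/\gamma}$ we have $b\le\exp\{r^{\gamma/2}\}$, and so
\[
\Piv(r)\le|B(b)||B(r)|\le Cr^d\exp\{3d\,r^{\gamma/2}\}\,b^{-2d}.
\]
Multiply the two bounds by $e^{-r^\gamma}$ and sum over $r\in\mathcal D$.
\end{proof}

The hypothesis of Lemma~\ref{lem_absorb} involves only scales much smaller than $b$. This lets us carry $(\mathrm C_r)$ and $(\mathrm D_r)$ along the interpolation by induction on $r$.

\begin{proof}[Proof of Proposition~\ref{prop_disc}]
Suppose that the conclusion fails at $\alpha_2\in(\alpha_*,1)$, and fix $\alpha_1\in(\alpha_*,\alpha_2)$. There is $r_0$ such that, for all $r\ge r_0$,
\begin{equation}\label{eq_fict}
\mu_{\alpha_1}\big(B(r)\lr\partial B(2r)\big)\ge2/r,\qquad\mu_{\alpha_2}\big(B(r)\nlr\partial B(\widehat r)\big)\ge2\,\widehat r^{\,-2d},
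\end{equation}
and also $\widehat r\ge2r$ and $(\log\widehat r)^{2/\gamma}<r$. Recall~\eqref{eq_eps}, and let $I_t=[\alpha_1+\varepsilon(t),\alpha_2-\varepsilon(t)]$. Take $T\ge r_0$ large, so that $I_{T-1}$ has non-empty interior. Define
\[
\mathbb Q^t_\alpha:=\Prob^{t,0}_\alpha\quad\text{for }t\ge T,\qquad\quad\mathbb Q^t_\alpha:=\Prob^{T,\,T-t}_\alpha\quad\text{for }T-1\le t\le T.
\]
We claim that $\mathbb Q^t_\alpha$ satisfies $(\mathrm C_r)$ and $(\mathrm D_r)$ for all $r\ge r_0$, $t\ge T-1$ and $\alpha\in I_t$.

Assume the claim at all scales in $[r_0,r)$, which is no assumption if $r=r_0$. Let $b\in\{2r,\widehat r\}$, $E=\{B(r)\lr\partial B(b)\}$ and $F(t,\alpha)=\mathbb Q^t_\alpha(E)$. Since $\ell\ge r_0$ and $(\log b)^{2/\gamma}<r$, Lemma~\ref{lem_absorb} applies. With Proposition~\ref{prop_diff} it gives
\[
|\partial_tF|\le2t^{-1-2\gamma}\,\partial_\alpha F+t^{-2}b^{-2d}\qquad\text{for }t\ne T,\ \alpha\in I_t.
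\]
Integrating from $t$ to $\infty$ along the two endpoints of the intervals, we get
\[
F\big(t,\alpha_1+\varepsilon(t)\big)\ge\mu_{\alpha_1}(E)-b^{-2d},\qquad F\big(t,\alpha_2-\varepsilon(t)\big)\le\mu_{\alpha_2}(E)+b^{-2d}.
\]
By~\eqref{eq_fict} and monotonicity in $\alpha$, the first bound with $b=2r$ gives $(\mathrm C_r)$. The second with $b=\widehat r$ gives $(\mathrm D_r)$. This proves the claim.

At $t=T-1$, the claim says that $\nu^T_\alpha$ satisfies $(\mathrm C_r)$ and $(\mathrm D_r)$ for all large $r$, on an interval of densities. This contradicts Proposition~\ref{prop_finite}.
\end{proof}

\section{Proof of Theorem~\ref{thm_main}: Local uniqueness for $\alpha$ above $\alpha_*$}\label{sec_super}

\begin{proposition}\label{prop_super}
The bound~\eqref{eq_super} holds for every $\alpha\in(\alpha_*,1)$.
\end{proposition}

We first explain how this completes the proof of the main results.

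\begin{proof}[Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_main}]
On $\LU(2L)$, every cluster of $\xi\cap B(L)$ of diameter at least $L/2$ is connected to a cluster of $\xi\cap B(2L)$ of diameter at least $L$. So on $\bigcap_{k\ge0}\LU(2^kL)$ such clusters exist, and all of them are connected to infinity. By Proposition~\ref{prop_super}, there is percolation for $\alpha>\alpha_*$. With Proposition~\ref{prop_sub} this gives $\alpha_c=\alpha_*$, and the theorem follows. The same observation gives the bound of the corollary for $\alpha>\alpha_c$. Two distinct infinite clusters would make $\LU(L)$ fail for all large $L$, which has probability zero.
\end{proof}

The event $\LU(L)$ is not monotone, so Theorem~\ref{thm_compare} does not apply to it. We therefore renormalize an increasing event, the existence of a \emph{net}, and recover $\LU(L)$ at the end by running the voter dynamics for a short time.

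\subsection{Paths with few closed sites}
Let $h=(\log r)^{K-2}$. Let $\mathcal A(y)$ be the increasing event that any two sites of $B(y,3r)$ are joined by a path in $B(y,6r)$ with at most $h$ closed sites.

\begin{lemma}\label{lem_hamming}
If $\alpha\in(\alpha_*,1)$, then $\mu_\alpha(\mathcal A(0)^c)\le r^{-3d}$ for all large $r$.
\end{lemma}
\begin{proof}
Fix $\alpha_*<\beta_1<\beta_2<\alpha$, and take $\tau=(\log r)^{2/\gamma}$. For events in $\mathcal G_{B(6r)}$, the error in Theorem~\ref{thm_compare} is smaller than any power of $r$. In particular, $\nu^\tau_{\beta_1}$ satisfies $(\mathrm C_r)$ for large $r$.

Fix $v,w\in B(3r)$. Let $H$ be the least number of closed sites on a path from $v$ to $w$ in $B(6r)$, and let $E=\{H=0\}$. We bound the mean of $H$ as in~\cite{GP97}. The function $H+|\xi\cap B(6r)|$ is increasing, so by FKG it is positively correlated with $E$. Under $\nu^\tau_\beta$ this gives
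\[
\nu^\tau_\beta(E)\,\E_\beta[H]\le\sum_{z\in B(6r)}\mathrm{Cov}\big(\one_E,\xi(z)\big)\le|B(\ell)|\sum_y\Inf_y(E)\le C\tau^{5d}\,\partial_\beta\nu^\tau_\beta(E).
\]
For the second inequality, note that the covariance is at most the probability that resampling the columns in $B(z,\ell)$ changes $\one_E$. Divide by $\nu^\tau_\beta(E)$ and integrate over $[\beta_1,\beta_2]$. Since $\E_\beta[H]$ is decreasing in $\beta$, Lemma~\ref{lem_twopoint} gives $\E_{\beta_2}[H]\le k/2$ for large $r$, where $k=\lceil\tau^{5d}\log^2r\rceil$.

We now work under $\nu^\tau_{\beta_2}$. Fix $j\ge1$, and let $S$ be the set of sites that can be reached from $v$ by a path in $B(6r)$ with at most $j$ closed sites. Then $\{H>j\}=\{w\notin S\}$. The event $\{S=S_0\}$ depends only on the sites within distance $1$ of $S_0$. Let $H'\le H$ be the value of $H$ when all sites within distance $2\ell+1$ of $S_0$ are declared open. Then $H'$ is independent of $\{S=S_0\}$, and on this event
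\[
H\le j+d(2\ell+1)+H'\le j+k+H'.
\]
As $\Prob(H'>k)\le1/2$, we obtain $\Prob(H>j+2k)\le\frac12\Prob(H>j)$. By the choice of $K$, we have $h=\tau^{5d}\log^5r$. So iteration gives $\Prob(H>h)\le2^{-\log^2r}$. A union bound over $v,w$ and Theorem~\ref{thm_compare} finish the proof.
\end{proof}

\subsection{Construction of a net}
Given $r$, tile $\Z^d$ by the \emph{cells} $B(x,r)$, $x\in(2r+1)\Z^d$. A \emph{net at scale $L$} is a connected open set $\Gamma\subseteq B(2L)$ such that every path in $B(L)$ of diameter at least $\sqrt L$, open or not, visits a cell that meets $\Gamma$. Let $\Net(L)$ be the increasing event that a net exists. For $L\ge Cr^2$, every net has two further properties.
\begin{itemize}
\item[(N1)] It comes within distance $2\sqrt L$ of every site of $B(L)$.
\item[(N2)] Every path in $B(L)$ of diameter at least $L/10$ visits at least $c\sqrt L$ cells that meet it.
\end{itemize}
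For (N1), apply the definition to a straight segment. For (N2), apply it to subpaths of diameter $\lceil\sqrt L\rceil$ at mutual distance at least $\sqrt L$.

We build nets by coarse graining.

\begin{lemma}\label{lem_coarse}
There are $\delta_0>0$ and $n_0$, depending only on $d$, with the following property. Let $n\ge n_0$ and consider a random configuration. Suppose that each $z\in\Z^d$ is \emph{good} with probability at least $1-\delta_0$, and that the field of good sites is $1000$-dependent. Suppose that each good $z$ has a connected open set $\Gamma_z\subseteq B(nz,10n)$ such that
\begin{itemize}
\item[(a)] $\Gamma_z\lr\Gamma_{z'}$ in $B(nz,20n)$ for every good neighbour $z'$ of $z$;
\item[(b)] every path from $B(nz,n)$ to $\partial B(nz,2n)$ visits a cell that meets $\Gamma_z$.
\end{itemize}
Then $\Prob(\Net(L)^c)\le\exp\{-L^{1/5}\}$ for all $L\ge n^4$.
\end{lemma}
\begin{proof}
Put $N=\lceil L/n\rceil$ and $m=\lfloor L^{1/4}/10\rfloor$. Let $\mathcal B$ be the set of sites of $B(2N)$ that are not good. For small $\delta_0$, counting paths shows that all $*$-components of $\mathcal B$ have diameter at most $m$, except with probability $CN^d2^{-m}\le\exp\{-L^{1/5}\}$. Assume that they do.

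Let $O$ be the infinite component of $\Z^d\setminus\mathcal B$, and let $V$ be a $*$-component of $O^c$. We use the boundary connectivity lemma~\cite{DP96,Tim13}: the sites of $V$ with a neighbour in $O$ form a $*$-connected set, and the sites of $O$ with a $*$-neighbour in $V$ form a connected set. The first set lies in $\mathcal B$, so $V$ has diameter at most $m$. The second set lets a path go around $V$. Hence every path of diameter greater than $m$ meets $O$, and $O\cap B(N)$ lies in a single component $O'$ of $O\cap B(N+m+1)$.

All sites of $O'$ are good. By (a), the sets $\Gamma_z$, $z\in O'$, lie in one connected open set $\Gamma\subseteq B(2L)$. The map $x\mapsto\lfloor x/n\rfloor$ sends a path in $B(L)$ of diameter at least $\sqrt L$ to a path in $B(N)$ of diameter greater than $m$, which meets $O'$. By (b), $\Gamma$ is a net.
\end{proof}

The first net comes from the sprinkling argument of Benjamini and Tassion~\cite{BT17}, which has a similar role in~\cite{DGRS23}.

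\begin{lemma}\label{lem_seed}
Let $\alpha\in(\alpha_*,1)$ and $L_0=\lceil\exp\{r^{d+1}\}\rceil$. Then $\limsup_{r\to\infty}\mu_\alpha(\Net(L_0))=1$.
\end{lemma}
\begin{proof}
Fix $\alpha_*<\beta_0<\beta_1<\beta_2<\alpha$. Let $r\to\infty$ along the sequence given by Proposition~\ref{prop_disc} at $\beta_0$. Let $G(x)$ be the increasing event that
\begin{itemize}
\item[(i)] $B(x,r)\lr\partial B(x,\widehat r)$, and
\item[(ii)] for some $s\in[2r,r^2]$, the event $\mathcal A(y)$ occurs for all $y\in\partial B(x,s)$.
\end{itemize}
Under $\nu^{\sqrt r}_{\beta_1}$, the radii $s$ that are multiples of $20r$ give independent attempts at (ii). By Lemma~\ref{lem_hamming} and Theorem~\ref{thm_compare}, each fails with probability at most $1/2$. Now take $\tau=r^{(d+2)/\gamma}$ and $\zeta\sim\nu^\tau_{\beta_2}$. We apply Theorem~\ref{thm_compare} once for (i) and twice for (ii), with errors $o(\widehat r^{\,-2d})$. This shows that $G(x)$ fails in $\zeta$ with probability at most $3\widehat r^{\,-2d}$. Let $n=\lfloor\widehat r/100\rfloor$. With probability tending to $1$, the event $G(x)$ occurs for all $x\in B(9n)$. We fix such a $\zeta$.

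Let $\mathcal C$ be the set of clusters of $\zeta\cap B(10n)$ that meet $\partial B(10n)$. By (i), every box $B(x,r)$ with $x\in B(9n)$ meets one of them. Let $\zeta'$ be the union of $\zeta$ and a sprinkling of density $\eta=\tau^{-4d}$. Note that
\[
\eta^h\ge\exp\{-C(\log r)^{K-1}\}\ge n^{-1/10}.
\]
We claim that, with probability tending to $1$,
\begin{equation}\label{eq_merge}
\text{all members of }\mathcal C\text{ that meet }B(7n)\text{ lie in one cluster of }\zeta'\cap B(10n).
\end{equation}
For $0\le i\le\lceil\log^2n\rceil$, let $V_i=B(8n-i\lfloor\sqrt n\rfloor)$. Two members of $\mathcal C$ are in the same \emph{$i$-class} if they are connected in $B(10n)$ using $\zeta$ and the sprinkling in $V_0\setminus V_i$. Let $N_i$ be the number of $i$-classes that meet $V_i$, meaning that one of their members does.

Condition on the sprinkling in $V_0\setminus V_i$, and suppose that at least two $i$-classes meet $V_{i+1}$. Fix one of them. Colour its members red and all other members of $\mathcal C$ blue. Spheres are connected, and each site of $B(9n)$ is within distance $r$ of a coloured site. So any sphere in $B(9n)$ that meets both colours contains a site within distance $r+1$ of both colours.

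Apply this to spheres centred at the origin in $V_i\setminus V_{i+1}$, at distance at least $5r^2$ from each other and from the boundary of this annulus. There are at least $n^{1/3}$ of them, and each gives a site $x$. Both colours cross the sphere around $x$ provided by (ii). That sphere therefore contains a site $y$ within distance $r+1$ of both colours. By $\mathcal A(y)$, some path in $B(x,2r^2)$ joins red to blue and has at most $h$ closed sites. These paths are disjoint. The sprinkling in $V_i\setminus V_{i+1}$ opens one of them, except with probability $\exp\{-n^{1/3}\eta^h\}\le\exp\{-n^{1/5}\}$.

Thus, except with probability $Cn^d\exp\{-n^{1/5}\}$, every $i$-class that meets $V_{i+1}$ merges with another $i$-class that meets $V_i$. Then $N_{i+1}\le N_i/2$. If only one $i$-class meets $V_{i+1}$, then $N_{i+1}=1$. As $N_0\le Cn^d$, this proves~\eqref{eq_merge}.

Call $0$ good if $G(x)$ occurs in $\zeta$ for all $x\in B(9n)$ and~\eqref{eq_merge} holds, and let $\Gamma_0$ be the cluster in~\eqref{eq_merge}. For other sites $z$, translate this definition by $nz$. It involves only the columns and the sprinkling in $B(nz,120n)$. Condition (b) of Lemma~\ref{lem_coarse} holds because $\Gamma_z$ meets every $B(x,r)$ with $x\in B(nz,6n)$. Condition (a) holds because the first site of a $\zeta$-open path from $B(nz,r)$ to $\partial B(nz,\widehat r)$ belongs to both $\Gamma_z$ and $\Gamma_{z'}$.

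Since $L_0\ge n^4$, we get $\Prob(\zeta'\in\Net(L_0))\to1$. We return to $\mu_\alpha$ by Lemma~\ref{lem_props}\textbf{(B)} and Theorem~\ref{thm_compare}. The error is $|B(2L_0)|\exp\{-r^{d+2}\}$, which tends to $0$.
\end{proof}

\subsection{Nets at all scales}
We now fix the cells and let $L$ grow. For the last step we need the net to avoid a sparse random set. An \emph{obstacle of density $\delta$} is obtained by selecting cells independently with probability $\delta$, and taking the union of the selected cells and all cells $*$-adjacent to them.

\begin{lemma}\label{lem_net}
Let $\alpha\in(\alpha_*,1)$. There exist $r\ge\mathsf R$ and $\delta_1,\rho>0$ such that the following holds. If $\xi\sim\mu_\alpha$ and $W$ is an independent obstacle of density at most $\delta_1$, then $\Prob(\xi\setminus W\notin\Net(L))\le\exp\{-L^\rho\}$ for all large $L$.
\end{lemma}
\begin{proof}
Write $f(\beta,L)$ for this probability when $\xi\sim\mu_\beta$. Given $W$, the event $\{\xi\setminus W\in\Net(L)\}$ is increasing, so Theorem~\ref{thm_compare} applies to it. Fix $\beta_0\in(\alpha_*,\alpha)$. By Lemma~\ref{lem_seed}, we can choose $r$ as large as we wish, and then $\delta_1$ small, so that $f(\beta_0,L_0)\le\delta_0/2$.

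Let $v=(2r+1)^d$ be the volume of a cell. For $L\ge L_0$, set $\tau=\tau(L)=L^{1/(16dv)}$. Then $\log\tau\ge cr$, and hence $\log L\le C(\log\tau)^{d+1}$. So for large $r$, and uniformly in $L\ge L_0$, the error in Theorem~\ref{thm_compare} for $\Lambda\subseteq B(2L^{16})$ is at most $\exp\{-\tau^{\gamma/2}\}\le\delta_0/4$. We claim that, when $\beta+3\tau^{-\gamma}<1$,
\begin{equation}\label{eq_cascade}
f(\beta,L)\le\delta_0/2\quad\Longrightarrow\quad f\big(\beta+3\tau^{-\gamma},L'\big)\le2\exp\{-\tau^{\gamma/2}\}\quad\text{for }L^4\le L'\le L^{16}.
\end{equation}

Let $\zeta\sim\nu^\tau_{\beta+\tau^{-\gamma}}$, and let $\zeta'$ be its union with a sprinkling of density $\tau^{-4d}$. A cell is entirely sprinkled with probability $L^{-1/4}$. Let $n\in[L/5,L/4]$ be a multiple of $2r+1$. If $\zeta\setminus W$ has a net at scale $L$ centred at $nz$, let $\Gamma_z$ be the first one in a fixed order. This happens with probability at least $1-3\delta_0/4$.

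Suppose that two neighbours $z,z'$ both have nets. By (N1), $\Gamma_{z'}$ contains a path in $B(nz,2n)$ of diameter at least $n$. By (N2), this path visits at least $c\sqrt L$ cells that meet $\Gamma_z$. These cells lie outside $W$. Except with probability $\exp\{-cL^{1/4}\}$, one of them is entirely sprinkled, and then it joins the two nets in $\zeta'\setminus W$.

Call $z$ good if it has a net, and this net is joined in this way to the net of each neighbour that has one. Then Lemma~\ref{lem_coarse} applies to $\zeta'\setminus W$. Lemma~\ref{lem_props}\textbf{(B)} and Theorem~\ref{thm_compare} now give~\eqref{eq_cascade}.

Apply~\eqref{eq_cascade} successively at the scales $L_k=L_0^{4^k}$. For large $r$, the total increase of density $\sum_k3\tau(L_k)^{-\gamma}$ is less than $\alpha-\beta_0$. Every $L'\ge L_1$ lies in some $[L_k^4,L_k^{16}]$, and $\tau(L_k)$ is then at least a fixed power of $L'$. The lemma follows.
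\end{proof}

\subsection{From nets to local uniqueness}
The last step must not change the density. We use the stationarity of $\mu_\alpha$ in place of a sprinkling.

\begin{proof}[Proof of Proposition~\ref{prop_super}]
Take $r$ and $\delta_1$ from Lemma~\ref{lem_net}. Run the voter model from $\xi_0\sim\mu_\alpha$ for time $t=\delta_1(2r+1)^{-d}$. The final configuration $\xi_t$ also has law $\mu_\alpha$.

For each cell $Q$ and each $x\in Q$, fix an enumeration of $Q$ that starts at $x$, in which every later site has a designated earlier neighbour. The \emph{sweep from $x$} is the event that the updates in $Q$ during $[0,t]$ are exactly the following: the sites of $Q\setminus\{x\}$ copy their designated neighbours, once each and in this order. It has a positive probability that does not depend on $x$, and it gives all of $Q$ the opinion $\xi_0(x)$.

Let $x(Q)$ be the first site of $\xi_0\cap Q$ in a fixed order, or the centre of $Q$ if there is none. Call $Q$ \emph{quiet} if it has no updates, \emph{swept} if the sweep from $x(Q)$ occurs, and \emph{wild} otherwise. These types are i.i.d.\ and independent of $\xi_0$. A cell is wild with probability at most $\delta_1$. Let $W$ be the obstacle generated by the wild cells.

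Let $\mathcal F$ be generated by $\xi_0$, the set of wild cells and the updates in $W$. Since $r\ge\mathsf R$, sites of $W$ copy only sites of $W$. So $\xi_t\cap W$ is $\mathcal F$-measurable. Given $\mathcal F$, the cells outside $W$ are independently swept with a fixed probability $\kappa>0$, and are quiet otherwise. Such a cell becomes entirely open if it is swept and meets $\xi_0$, and is unchanged otherwise. In particular, $\xi_t\supseteq\xi_0\setminus W$.

Condition on $\mathcal F$, and suppose that $\xi_0\setminus W$ contains a net $\Gamma$ at scale $L$. By (N1), $\xi_t\cap B(L)$ has a cluster of diameter at least $L/2$. Fix $y\in B(L)$. Explore its cluster in $\xi_t\cap B(L)$ site by site, and reveal the type of a cell when one of its sites is first examined. Each newly revealed cell that meets $\Gamma$ is swept with conditional probability $\kappa$. If it is swept, it is entirely open and joins $y$ to $\Gamma$ in $B(2L)$.

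If the cluster of $y$ has diameter at least $L/10$, then by (N2) at least $c\sqrt L$ such cells are revealed. So the probability that the cluster is this large and is not joined to $\Gamma$ in $B(2L)$ is at most $(1-\kappa)^{c\sqrt L}$. By Lemma~\ref{lem_net} and a union bound over $y$,
\[
\mu_\alpha\big(\LU(L)^c\big)\le\exp\{-L^\rho\}+|B(L)|\,(1-\kappa)^{c\sqrt L}
\]
for all large $L$. This gives~\eqref{eq_super} with a smaller $\rho$.
\end{proof}

\section{Appendix - Proof of Proposition~\ref{prop_finite}}
We adapt the arguments of Duminil-Copin, Raoufi and Tassion~\cite{DRT19} and of Grimmett and Marstrand~\cite{GM90}, the latter in the seedless form of~\cite{MT17}. A similar adaptation is made in~\cite[Section 6]{DGRS23}. In this section constants may also depend on $\tau$, $\alpha$ and $\beta$.

\medskip
\noindent\textbf{Exponential decay or percolation.} For $s\in[\alpha/2,\beta]$, let $\theta_n(s)=\nu^\tau_s(0\lr\partial B(n))$ and $\Sigma_n=\sum_{k<n}\theta_k$. The OSSS inequality~\cite{OSSS05} states that $\mathrm{Var}(\one_E)\le\sum_y\delta_y\Inf_y(E)$, where $\delta_y$ is the probability that a given algorithm determining $E$ queries the column of $y$.

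For $E=\{0\lr\partial B(n)\}$, choose $k\in\{1,\dots,n\}$ uniformly and explore the clusters of $\partial B(k)$ in $B(n)$. The column of $y$ is queried only if some site of $B(y,\ell+1)\cap B(n)$ lies on $\partial B(k)$ or is connected to it. So $\delta_y\le C\Sigma_n/n$. With parts \textbf{(B)} and \textbf{(C)} of Lemma~\ref{lem_props}, we get
\[
\theta_n'\ge c\,\frac n{\Sigma_n}\,\theta_n.
\]
By~\cite[Lemma 3.1]{DRT19}, this implies that there is $s_0\in[\alpha/2,\beta]$ such that $\theta_n(s)$ decays exponentially for $s<s_0$, and $\lim_n\theta_n(s)>0$ for $s>s_0$. If $\alpha<s_0$, we are done. Otherwise $\zeta\sim\nu^\tau_{(\alpha+\beta)/2}$ percolates, which we assume from now on. Fix $\eta>0$ so small that the union of $\zeta$ and a sprinkling of density $200\eta$ is dominated by $\nu^\tau_\beta$.

\medskip
\noindent\textbf{A finite-size event.} A \emph{facet} of $B(N)$ is an image of $\{N\}\times[0,N]^{d-1}$ under a symmetry of the box. For every $\delta>0$ there are $k\ge10\ell$ and $N\ge2k$ such that
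\begin{equation}\label{eq_facet}
\Prob\big(S\lr\Delta\text{ in }\zeta\cap B(N)\big)\ge1-\delta\quad\text{for all facets }\Delta\text{ and all }S\subseteq B(k),\ |S|\ge k/2.
\end{equation}
Indeed, the field $\one\{x\lr\infty\}$ is a factor of i.i.d., so its covariances tend to zero. By Chebyshev's inequality, $\Prob(S\lr\infty)\to1$ uniformly as $|S|\to\infty$. By FKG and symmetry, $\Prob(B(k)\lr\Delta\text{ in }B(N))\to1$ as $k\to\infty$, uniformly in $N>k$. The infinite cluster is unique by finite energy~\cite{BK89}. So for fixed $k$, the probability that two distinct clusters of $\zeta\cap B(N)$ join $B(k)$ to $\partial B(N)$ tends to zero as $N\to\infty$. These three facts give~\eqref{eq_facet}.

\medskip
\noindent\textbf{One step of growth.} Let $S$ be a finite set with $|S\cap B(k)|\ge k/2$. Let $S^+$ be the set of sites within distance $2\ell+1$ of $S$, and let $\Delta$ be a facet disjoint from $S^+$. A \emph{contact} is a site outside $S^+$ that has a neighbour in $S^+$ and is connected to $\Delta$ in $\zeta\cap B(N)\setminus S^+$. The contacts depend only on $\zeta$ outside $S^+$. Closing their neighbours in $S^+$ disconnects $S$ from $\Delta$ in $B(N)$. By finite energy and~\eqref{eq_facet}, there are at most $j$ contacts with probability at most $C^j\delta$.

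If there are more than $j$ contacts, then $B(2N)$ contains at least $cj$ disjoint paths, each of length at most $d(2\ell+2)$, that join contacts to $S$. Choose $j$ large and then $\delta$ small. With probability at least $3/4$, a sprinkling of density $\eta$ in $B(2N)$ then opens such a path.

\medskip
\noindent\textbf{Percolation in a slab.} Let $\mathbb S=\Z^2\times[-3N,3N]^{d-2}$, and declare $B(2k)$ open. We add sprinklings one at a time. Let $S$ be the cluster of $B(2k)$ in $\mathbb S$, formed by $\zeta$ and the sprinklings added so far. We stop if $S$ is infinite. Otherwise the history is determined by these sprinklings and by $\zeta$ within distance $1$ of $S$. So, given the history, $\zeta$ outside $S^+$ has its original law.

We grow a set of \emph{reached} sites $z\in\Z^2\times\{0\}^{d-2}$, each with a point $x_z\in B(Nz,N)\cap S^+$. We start with $z=0$ and $x_0=0$. Since $S$ is connected and has diameter at least $4k$, we have $|S\cap B(x_z,k)|\ge k/2$. Take an unexamined edge from a reached site $z$ to an unreached site $z'$. Some facet $\Delta$ of $B(x_z,N)$ lies in $B(Nz',N)$. Add a fresh sprinkling of density $\eta$ in $B(x_z,2N)\subseteq\mathbb S$. If the new set $S^+$ meets $\Delta$, declare $z'$ reached and choose $x_{z'}\in S^+\cap\Delta$.

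By the previous step, each examination succeeds with conditional probability at least $3/4$. This exceeds the threshold of bond percolation on $\Z^2$. So, with positive probability, $S$ becomes infinite or grows without bound. Each site receives fewer than $200$ sprinklings. Hence some site is connected to infinity in $\mathbb S$ with positive $\nu^\tau_\beta$-probability.

Since $d\ge3$, for large $n$ the box $B(n)$ contains $cn$ translates of this site whose slabs are at mutual distance greater than $2\ell$. They give independent chances of a connection to infinity. Therefore $\nu^\tau_\beta(B(n)\nlr\infty)\le e^{-cn}$ for large $n$. \qed

\end{document}
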